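\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thma}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{art}[thm]{}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Div}{\widehat{\operatorname{Div}}}
\newcommand{\NS}{\widehat{\operatorname{N}}{}^1}
\newcommand{\dvs}{\widehat{\operatorname{div}}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{An Artin--Whaples Theorem for Finitely Generated Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

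\begin{abstract}
We characterize finitely generated fields and their Moriwaki heights among all fields with a product formula. Such a field is finitely generated of Kronecker dimension $d$, with heights given by a big and nef polarization, if and only if it has a valuation with value group $\ZZ^d$ and finite residue field which is bounded by the height. The polarization is unique and lies in a completion of the space of arithmetic divisors. We find it by solving the Minkowski problem in Arakelov geometry. It follows that every height on a finitely generated field of dimension at least two is a difference of two polarized heights. An example on $\QQ(t)$ shows that the completion cannot be avoided.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The height of a point of projective space is independent of its coordinates because of the product formula. Artin and Whaples \cite{AW} discovered that this formula nearly determines the field. If one of the absolute values in it is archimedean, or discrete with finite residue field, then the field is a global field and the formula is the usual one.

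Heights are also needed over larger fields. In \cite{GuM}, Gubler introduced \emph{$M$-fields}. These are fields $K$ with a family of absolute values $|\cdot|_v$, indexed by a measure space $(M,\mu)$, such that $v\mapsto\log|f|_v$ is integrable for all $f\in K^\times$. We always assume the product formula, which says that these integrals vanish. The height of $x\in\PP^n(K)$ is
\[
h(x)=\int_M\log\max_i|x_i|_v\,d\mu(v),
\]
and we put $h(f)=h(1:f)$ for $f\in K$. The proper adelic curves of Chen--Moriwaki \cite{CM} and the globally valued fields of Ben Yaacov--Hrushovski \cite{BH} are variants of this notion; see \cite{BDHS} for a comparison.

The basic examples come from the work of Moriwaki \cite{Mor}. Let $K$ be the function field of an arithmetic variety of dimension $d$, and let $H$ be a nef hermitian line bundle on it. A point $x\in\PP^n(K)$ defines an arithmetic divisor $D_x$ on a blow-up, and its Moriwaki height is the intersection number
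\[
h_H(x)=H^{d-1}\cdot D_x.
\]
This is the height of an $M$-field structure on $K$ (\cite[Example 11.22]{GuPisa}, \cite[Theorem 2.4]{BPS3}). Gubler and Hertel \cite{GH} extended this to adelic polarizations, and found that non-discrete absolute values then enter the product formula. All these results start from a polarization. In this paper, we start from an abstract product formula and recover both the finite generation of the field and the polarization. Our main result is Theorem \ref{thmC}.

In Section \ref{sec1}, we consider the arithmetic divisors on all models of a finitely generated field $K$ of Kronecker dimension $d$, in any characteristic. The pseudo-effective order defines a seminorm on this space, and we denote the completion by $\NS(K)$. A \emph{polarization} is a limit $H\in\NS(K)$ of nef divisors with $H^d>0$. Every $M$-field structure on $K$ gives a \emph{positive functional}, that is, a linear form $\ell$ on divisors which is non-negative on the pseudo-effective ones. It is characterized by $\ell(D_x)=h(x)$. We call $\ell$ \emph{non-degenerate} if it has a positive lower bound on the nef divisors of volume one.

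In Section \ref{sec2}, we solve the arithmetic version of Minkowski's problem.

\begin{thma}\label{thmA}
Let $K$ be a finitely generated field of Kronecker dimension $d\geq2$. Then $H\mapsto H^{d-1}$ is a bijection from the polarizations of $K$ onto the non-degenerate positive functionals.
\end{thma}

In fact, this map is a homeomorphism (Theorem \ref{minkowski}). Tested on the divisors lying over one place of $\QQ$, the equation $H^{d-1}=\ell$ is a Monge--Amp\`ere equation. Here these equations are solved at all places together, and the underlying line bundle is one of the unknowns.

The geometric problem was solved on a fixed variety by Lehmann--Xiao \cite{LX} and by Ben Yaacov--Hrushovski \cite{BH}, and for b-divisors by Dang--Favre \cite[Theorem C]{DF}. We take from these papers the idea of minimizing $\ell$ at fixed volume, and in positive characteristic Theorem \ref{thmA} is close to their results. In the arithmetic case, positive functionals were known to be pointwise limits of explicit ones, by Szachniewicz \cite{Sz} and by Zhang \cite[Proposition 1.1.1]{Zh}. Zhang also solves local Monge--Amp\`ere equations for a fixed line bundle. The obstacle to an exact global solution is that already the divisors on a single arithmetic model form an infinite-dimensional space. We avoid compactness altogether. Using Ikoma's arithmetic Diskant inequality \cite{Ik}, we show that every minimizing sequence is a Cauchy sequence.

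Theorem \ref{thmA} leads to a description of all product formulas, including the degenerate ones. We fix a big and nef divisor $A$ on a model of $K$. In characteristic zero, we denote by $h^{\mathrm{geom}}_A$ the classical height of $K$ as a function field over $\QQ$, polarized by the generic fiber of $A$.

\begin{thma}\label{thmB}
Let $h$ be the height of any $M$-field structure on a finitely generated field $K$ of Kronecker dimension $d\geq2$.
\begin{enumerate}[\upshape(i)]
\item There is a unique polarization $H$ with $h=h_H-h_A$.
\item If $K$ has characteristic zero and $h(2)>0$, then for every $\varepsilon>0$ there is a unique polarization $H$ with $h=h_H-\varepsilon h_A^{\mathrm{geom}}$.
\item If $d=2$, then there is a unique nef class $H\in\NS(K)$ with $h=h_H$.
\end{enumerate}
\end{thma}

In Section \ref{sec3}, we drop every finiteness assumption on $K$. Let $n_K(T)$ be the number of $f\in K$ with $h(f)\leq T$.

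\begin{thma}[Artin--Whaples theorem in dimension $d$]\label{thmC}
Let $K$ be any $M$-field and let $d\geq1$ be an integer. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item The field $K$ has a valuation $\nu$ with finite residue field and with value group isomorphic to $\ZZ^d$, such that $\|\nu(f)\|=O(h(f)+1)$ for $f\in K^\times$.
\item The Kronecker dimension of $K$ is at least $d$, and
\[
\liminf_{T\to\infty}T^{-d}\log n_K(T)<\infty.
\]
\item The field $K$ is finitely generated of Kronecker dimension $d$, and there are $c>0$ and a polarization $H$ with $H^d=1$ such that $h=c\,h_H$ on $\PP^n(K)$ for all $n$.
\end{enumerate}
In this case, $c$ and $H$ are unique, and $\log n_K(T)$ has the exact order of growth $T^d$.
\end{thma}

The case $d=1$ contains the theorem of Artin and Whaples (Remark \ref{classical}). The growth condition in (ii) cannot be replaced by the finiteness of $n_K(T)$, since the compositum of all quadratic fields has the Northcott property \cite{BZ}. For degenerate product formulas in dimension $d\geq3$, we obtain only Theorem \ref{thmB}, and not a representation by a single nef class.

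In the classical theorem, every place of $K$ has to occur in the product formula. This fails completely for $d=2$, as we show in \S\,\ref{exotic}.

\begin{thma}\label{thmD}
There is a Borel probability measure $\mu$ on $\CC$ such that
\[
\int_\CC\log|P|\,d\mu=0\qquad\text{for every primitive polynomial }P\in\ZZ[t].
\]
It can be chosen such that, together with the $p$-adic Gauss norms, it makes $\QQ(t)$ an $M$-field which satisfies the conditions of Theorem \ref{thmC} with $d=2$.
\end{thma}

No closed point of $\PP^1_\QQ$ contributes to this product formula. Its polarization therefore comes neither from a model nor from a metrized line bundle as in \cite{GH}.

\subsection*{Terminology}
The Kronecker dimension $\dim K$ of a field is its transcendence degree over the prime field, increased by one in characteristic zero. The measure of an $M$-field is positive, and we allow trivial absolute values. Every subfield of an $M$-field is again an $M$-field. A valuation is a Krull valuation. In Theorem \ref{thmC}, the ordering of $\ZZ^d$ is arbitrary and $\|\cdot\|$ is any norm on $\RR^d$. An equality of heights is meant on $\PP^n(K)$ for all $n$.

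\section{Divisors, heights and polarizations}\label{sec1}

In this section, $K$ is a finitely generated field of dimension $d\geq1$. We first collect the results on volumes that we need. Then we translate $M$-field structures into linear forms on divisors, and we introduce polarizations.

\subsection{Arithmetic divisors and their volumes}

\begin{art}
In characteristic zero, a \emph{model} of $K$ is a normal integral scheme $B$ with function field $K$ which is projective and flat over $\ZZ$ and has smooth generic fiber. A \emph{divisor} on $B$ is an arithmetic $\RR$-Cartier divisor of $C^0$-type as in \cite{MorZ}. It consists of an $\RR$-Cartier divisor, given locally by $\sum a_i\operatorname{div}(f_i)$, and a conjugation invariant Green function $g$ on $B(\CC)$ such that $g+\sum a_i\log|f_i|^2$ extends continuously. It is \emph{effective} if its multiplicities and $g$ are non-negative. It is \emph{nef} if it is nef on the fibers, $g$ is of plurisubharmonic type, and all algebraic points have non-negative height. The principal divisor of $f\in K^\times$ is $\dvs(f)=(\operatorname{div}f,-\log|f|^2)$.

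In characteristic $p$, a model is a normal projective variety over $\FF_p$ with function field $K$, and a divisor is an $\RR$-Cartier divisor. Intersection numbers are computed over $\FF_p$ and multiplied by $\log p$.

In both cases, any two models are dominated by a third. We write $\Div(K)$ for the direct limit of the real vector spaces of divisors.
\end{art}

\begin{art}
For $D\in\Div(K)$, let $\hat H^0(D)$ consist of $0$ and the $f\in K^\times$ such that $D+\dvs(f)$ is effective. The \emph{volume} of $D$ is
\[
\vol(D)=\lim_{m\to\infty}\frac{\log\#\hat H^0(mD)}{m^d/d!}.
\]
The divisor $D$ is \emph{big} if $\vol(D)>0$. It is \emph{pseudo-effective} if its sum with every big divisor is big. We write $D\preceq D'$ if $D'-D$ is pseudo-effective.
\end{art}

\begin{thm}\label{facts}
Let $N,N',N''$ be nef divisors.
\begin{enumerate}[\upshape(a)]
\item The limit defining the volume exists. The volume is homogeneous of degree $d$ and continuous on finite-dimensional subspaces. Big, nef, effective and principal divisors are pseudo-effective.
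\item For nef $N_1,\dots,N_{d-1}$, the intersection number $N_1\cdots N_{d-1}\cdot D$ is linear in $D\in\Div(K)$ and non-negative for $D\succeq0$. It is symmetric and multilinear on differences of nef divisors, and $\vol(N)=N^d$. Pull-back to a finite extension of $K$ multiplies intersection numbers by the degree.
\item \textup{(Siu's inequality)} We have $\vol(N-N')\geq N^d-d\,N^{d-1}N'$.
\item \textup{(Fujita approximation)} If $D$ is big, then $\vol(D)$ is the supremum of $P^d$ over the nef divisors $P\in\Div(K)$ with $P\preceq D$.
\item \textup{(Khovanskii--Teissier inequalities)} If $d\geq2$, then
\begin{align*}
(N^{d-1}N')^d&\geq(N^d)^{d-1}\,N'^d,\\
(NN'^{d-2}N'')^{d-1}&\geq(N^{d-1}N'')\,(N'^{d-1}N'')^{d-2}.
\end{align*}
\item \textup{(Diskant's inequality)} Let $d\geq2$ and $N^d=N'^d=1$, and put $a=(N^{d-1}N')^{1/(d-1)}$. Then $N\succeq\bigl(a-(a^d-1)^{1/d}\bigr)N'$.
\end{enumerate}
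\end{thm}

\begin{proof}
In characteristic zero, we refer to \cite[\S\S\,5--6]{MorZ} and \cite[\S\,2]{Ik} for (a) and (b). Part (c) is due to Yuan \cite[Theorem 2.2]{Yu}; see \cite[Theorem 4.10]{BS} for $\RR$-divisors. Part (d) is due to Chen \cite{Ch} and Yuan \cite{YuV}; see \cite[\S\,5]{MorZ} for $\RR$-divisors. Parts (e) and (f) are in \cite[\S\,2 and Theorem A]{Ik}. The geometric form of (f) goes back to \cite{BFJ}. For positive characteristic, see \cite{Cut}, where the base field is arbitrary, and \cite{FKL} for the Hilbert function of an $\RR$-divisor.
\end{proof}

\begin{art}\label{Dx}
A non-zero tuple $x=(x_0,\dots,x_n)$ in $K$ defines a morphism from a suitable model to $\PP^n_\ZZ$. Let $D_x$ be the divisor whose invertible sheaf is generated by $x_0,\dots,x_n$ inside $K$. In characteristic zero, we equip it with the Green function $2\log\max_i|x_i|$. It represents the pull-back of $\mathcal O(1)$ with the canonical metric, and hence it is nef. Rescaling $x$ changes $D_x$ by a principal divisor.

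We put $U=D_{(1,2)}$. Thus $U=(0,2\log2)$ in characteristic zero, and $U=0$ otherwise.
\end{art}

\begin{ex}\label{toric}
We choose a transcendence basis of $K$, and denote by $K_0$ the subfield $\QQ(t_1,\dots,t_{d-1})$ or $\FF_p(t_1,\dots,t_d)$ which it generates. Let $A_0=D_a$, where $a=(1,2,t_1,\dots,t_{d-1})$ or $a=(1,t_1,\dots,t_d)$, respectively.

In characteristic $p$, we have $A_0^d=\log p$ on $K_0$. In characteristic zero, $A_0$ is a toric divisor on $\PP^{d-1}_\ZZ$. Its archimedean roof function on the standard simplex is $(1-\sum m_i)\log2$, and the other roof functions vanish. The toric height formula \cite[Chapter 5]{BPS} gives $A_0^d=\log2$ on $K_0$. In both cases, we obtain on $K$ that
\begin{equation}\label{volA}
\vol(A_0)\geq[K:K_0]\log2.
\end{equation}

Let $P,Q$ be non-zero coprime polynomials in the $t_i$ over $\ZZ$ or $\FF_p$. In characteristic $p$, the height $h_{A_0}(P/Q)$ on $K_0$ equals $\max(\deg P,\deg Q)\log p$. In characteristic zero, we have
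\begin{equation}\label{heightA}
h_{A_0}(P/Q)\geq\int_{|t_1|=\dots=|t_{d-1}|=2}\log\max(|P|,|Q|),
\end{equation}
for the Haar probability measure. Indeed, by \cite[Theorem 2.4]{BPS3}, the height is the sum of this integral and of contributions of the prime divisors of $\PP^{d-1}_\ZZ$. The hyperplane at infinity contributes a non-negative term, and the other prime divisors contribute zero by coprimality.
\end{ex}

\subsection{The functional of an $M$-field}

The material of this subsection belongs to the dictionary developed in \cite{Sz} and \cite{BDHS}. We prove the part that we use.

\begin{art}\label{green}
Let $D$ be a divisor on a model $B$ and let $|\cdot|_v$ be an absolute value on $K$. If $v$ is non-archimedean, then it has a center on $B$. Writing $D=\sum a_i\operatorname{div}(f_i)$ near the center, we put $g_D(v)=-\sum a_i\log|f_i|_v$. If $v$ is archimedean, then $|\cdot|_v=|\sigma(\cdot)|^s$ for an embedding $\sigma\colon K\to\CC$. We view $\sigma$ as a point of $B(\CC)$ and put $g_D(v)=s\,g(\sigma)/2$. The function $g_D$ is linear in $D\in\Div(K)$, and
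\[
g_{\dvs(f)}(v)=-\log|f|_v,\qquad g_{D_x}(v)=\log\max_i|x_i|_v.
\]

The divisor $D$ is effective if and only if $g_D\geq0$. For the ``if'' part, we use the absolute values of the prime divisors of $B$ and the density of the embeddings $\sigma$ in $B(\CC)$. For the converse, note that the vectors $(a_i)$ for which $\sum a_i\operatorname{div}(f_i)$ is effective on a given open set form a rational polyhedral cone. For its integral points, the function $\prod f_i^{a_i}$ is regular by normality. In particular, $D$ is determined by $g_D$.
\end{art}

\begin{lemma}\label{density}
For $D\in\Div(K)$ and $\varepsilon>0$, there is a real linear combination $D'$ of divisors $D_x$ such that $\varepsilon U\pm(D-D')$ are effective.
\end{lemma}

\begin{proof}
Every Cartier divisor on a model $B$ is a difference of two globally generated ones, and these underlie divisors of the form $D_x$. This settles the case of characteristic $p$. In characteristic zero, it reduces us to $D=(0,2\varphi)$, where $\varphi$ is a continuous function on the quotient of $B(\CC)$ by complex conjugation.

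Let $\Lambda$ be the set of those $\varphi$ for which $(0,2\varphi)$ is a rational linear combination of divisors $D_x$. We have
\[
g_{D_x}+g_{D_y}=g_{D_{x\otimes y}},\qquad \max(g_{D_x},g_{D_y})=g_{D_{(x,y)}}.
\]
Hence the $\QQ$-span of the $g_{D_x}$ is closed under maxima, and so is $\Lambda$. Moreover, $\Lambda$ contains the constant $\log2$.

Let $x$ define an embedding of $B$ into $\PP^n_\ZZ$, and let $b\in\ZZ^{n+1}$. The divisor $D_{(x,\langle b,x\rangle)}-D_x$ shows that $\Lambda$ contains the function
\[
z\longmapsto\log^+\bigl(|\langle b,z\rangle|/\max_i|z_i|\bigr).
\]
Suppose that all these functions agree at two points $z,z'$, with coordinates normalized by $\max|z_i|=\max|z_i'|=1$. Using multiples of $b$, we get $|\langle b,z\rangle|=|\langle b,z'\rangle|$ for all $b$. So $(z_i)$ and $(z'_i)$ have the same Gram matrix in $\CC=\RR^2$, and the two points are equal or conjugate. By the lattice version of the Stone--Weierstrass theorem, $\Lambda$ is uniformly dense.
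\end{proof}

\begin{defn}
A \emph{positive functional} is a linear form $\ell\colon\Div(K)\to\RR$ with $\ell(D)\geq0$ for all $D\succeq0$.
\end{defn}

\begin{prop}\label{functional}
A positive functional is determined by its values on the divisors $D_x$. If $K$ is an $M$-field, then $\ell(D)=\int_Mg_D\,d\mu$ is a positive functional with $\ell(D_x)=h(x)$.
\end{prop}

\begin{proof}
In Lemma \ref{density}, we have $|\ell(D-D')|\leq\varepsilon\ell(U)$ for every positive functional $\ell$. This proves the first claim. We also have $|g_D-g_{D'}|\leq\varepsilon g_U$, and so $g_D$ is measurable and integrable on $M$. The integral is non-negative on effective divisors, and it vanishes on principal divisors by the product formula. Hence it is non-negative on big divisors. If $D\succeq0$, then $D+\varepsilon A_0$ is big for all $\varepsilon>0$, and we get $\ell(D)\geq0$.
\end{proof}

Conversely, every positive functional comes from an $M$-field structure, by the representation theorem in \cite{BDHS}. Our proofs do not use this fact.

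\subsection{Polarizations}

\begin{art}\label{norm}
We fix a big and nef divisor $A$ and define
\[
\|D\|=\inf\{t>0\mid -tA\preceq D\preceq tA\}.
\]
By the continuity of the volume, this is a finite seminorm on $\Div(K)$. Another choice of $A$ gives an equivalent seminorm. The definition resembles that of the boundary norm of Yuan--Zhang \cite{YZ}, with pseudo-effectivity in place of effectivity and without a fixed open set.

Principal divisors have seminorm zero. Differences of nef divisors are dense by Lemma \ref{density}. Every positive functional satisfies $|\ell(D)|\leq\ell(A)\|D\|$. If $N$ is nef, then Siu's inequality shows that $tA-N$ is big as soon as $tA^d>dA^{d-1}N$. Hence
\begin{equation}\label{normnef}
\|N\|\leq d\,\frac{A^{d-1}N}{A^d}.
\end{equation}
For nef divisors $N_i$ and any $D$, repeated use of Theorem \ref{facts}(b) gives
\begin{equation}\label{multibound}
|N_1\cdots N_{d-1}\cdot D|\leq A^d\,\|N_1\|\cdots\|N_{d-1}\|\,\|D\|.
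\end{equation}
\end{art}

\begin{art}\label{products}
Let $\NS(K)$ be the Hausdorff completion of $\Div(K)$. A class $H\in\NS(K)$ is \emph{nef} if it is the limit of a sequence of nef divisors $N_j$. For nef $P$, we have
\[
N_j^{d-1}P-N_k^{d-1}P=\sum_{i=0}^{d-2}N_j^iN_k^{d-2-i}P\cdot(N_j-N_k).
\]
By \eqref{multibound}, the sequence $N_j^{d-1}P$ converges. By density and \eqref{multibound} again, $N_j^{d-1}D$ converges for every $D\in\Div(K)$. The limit $H^{d-1}\cdot D$ depends only on $H$, and it defines a positive functional $H^{d-1}$. In the same way, $H^d=\lim N_j^d$ is well-defined. For nef classes $H,H'$ in a bounded set and any nef divisor $P$, we obtain
\begin{equation}\label{lipschitz}
|H^{d-1}P-H'^{d-1}P|\leq C\,\|H-H'\|\,\|P\|,
\end{equation}
where $C$ depends only on the bounded set. In particular, $H^{d-1}N_j$ tends to $H^d$.
\end{art}

\begin{defn}
A \emph{polarization} of $K$ is a nef class $H\in\NS(K)$ with $H^d>0$. For every nef class $H$, we put $h_H(x)=H^{d-1}\cdot D_x$.
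\end{defn}

\begin{ex}\label{dimone}
Let $d=1$, so that $K$ is a global field. By Minkowski's theorem or Riemann--Roch, a divisor is pseudo-effective if and only if its degree is non-negative. Hence the degree identifies $\NS(K)$ with $\RR$, and every positive functional is a multiple of $H^0=\deg$.
\end{ex}

\section{The arithmetic Minkowski problem}\label{sec2}

In this section, $K$ is finitely generated of dimension $d\geq2$. We show in \S\,\ref{minimizing} that minimizing sequences converge. Theorems \ref{thmA} and \ref{thmB} are deduced in the two remaining subsections.

\subsection{Minimizing sequences}\label{minimizing}

\begin{defn}
For a positive functional $\ell$, we put
\[
c(\ell)=\inf\{\ell(N)\mid N\in\Div(K)\text{ nef},\ N^d=1\}.
\]
We call $\ell$ \emph{non-degenerate} if $c(\ell)>0$. A \emph{minimizing sequence} is a sequence of nef divisors $N_j$ with $N_j^d=1$ and $\ell(N_j)\to c(\ell)$.
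\end{defn}

The infimum runs over all models of $K$. Therefore Fujita approximation gives
\begin{equation}\label{isoper}
\ell(D)\geq c(\ell)\vol(D)^{1/d}\qquad\text{for every big divisor }D.
\end{equation}
This will allow us to perturb a minimizing sequence outside of the nef cone.

\begin{lemma}\label{coercive}
If $\ell$ is non-degenerate, then there is a constant $C$ such that every nef divisor $N$ satisfies $A^{d-1}N\leq C\ell(N)$ and $\|N\|\leq C\ell(N)$.
\end{lemma}

\begin{proof}
For $t>\ell(N)$, we have
\[
t^d(1+\ell(A))^d\geq\ell(N+tA)^d\geq c(\ell)^d(N+tA)^d\geq c(\ell)^d\,d\,t^{d-1}A^{d-1}N.
\]
We divide by $t^{d-1}$ and let $t$ decrease to $\ell(N)$. This proves the first inequality. The second one follows from \eqref{normnef}.
\end{proof}

\begin{lemma}\label{variation}
Let $c(\ell)=1$ and $R>0$. There are $C,t_0>0$ with the following property. Let $0<t\leq t_0$, and let $N,P$ be nef divisors with $\|N\|,\|P\|\leq R$, $N^d=1$ and $\ell(N)\leq1+t^2$. Then
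\[
|N^{d-1}P-\ell(P)|\leq Ct.
\]
\end{lemma}

\begin{proof}
For both signs, we have
\[
\vol(N\pm tP)\geq1\pm d\,t\,N^{d-1}P.
\]
For the plus sign, this follows by expanding $(N+tP)^d$. For the minus sign, it is Siu's inequality. By \ref{norm}, the numbers $N^{d-1}P$ and $\ell(P)$ are bounded in terms of $R$. In particular, $N\pm tP$ is big if $t_0$ is small. Now \eqref{isoper} gives
\[
1\pm d\,t\,N^{d-1}P\leq\bigl(1+t^2\pm t\,\ell(P)\bigr)^d\leq1\pm d\,t\,\ell(P)+Ct^2,
\]
with $C$ independent of $N$, $P$ and $t$. This proves the claim.
\end{proof}

The estimate is uniform in $P$ and does not depend on the models involved. So we may take for $P$ another member of the same minimizing sequence.

\begin{prop}\label{cauchy}
Let $\ell$ be non-degenerate. Then all minimizing sequences converge in $\NS(K)$ to the same polarization $H$. It satisfies $H^d=1$ and $\ell=c(\ell)H^{d-1}$.
\end{prop}

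\begin{proof}
We may assume that $c(\ell)=1$. Let $(N_j)$ be a minimizing sequence. By Lemma \ref{coercive}, there is $R$ with $\|N_j\|<R$ for all $j$. Lemma \ref{variation} shows that
\[
\lim_{j\to\infty}\ \sup_k\,|N_j^{d-1}N_k-\ell(N_k)|=0.
\]
Hence $N_j^{d-1}N_k\to1$ as $j,k\to\infty$. Let $\varepsilon>0$. By Diskant's inequality, we have $N_j\succeq(1-\varepsilon)N_k$ for all large $j$ and $k$. Therefore
\[
N_j-N_k\succeq-\varepsilon N_k\succeq-\varepsilon RA.
\]
Exchanging $j$ and $k$, we get $\|N_j-N_k\|\leq\varepsilon R$. So the sequence converges to a nef class $H$, and $H^d=1$. Interlacing two minimizing sequences gives another one, and hence the limit is independent of the sequence.

For a fixed nef divisor $P$, Lemma \ref{variation} gives $H^{d-1}P=\lim N_j^{d-1}P=\ell(P)$. This applies to all divisors $D_x$, and so $H^{d-1}=\ell$ by Proposition \ref{functional}.
\end{proof}

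\subsection{Existence and uniqueness}

We equip the set of positive functionals with the topology of uniform convergence on the nef divisors of seminorm at most one. The following result contains Theorem \ref{thmA}.

\begin{thm}\label{minkowski}
The map $H\mapsto H^{d-1}$ is a homeomorphism from the polarizations of $K$ onto the non-degenerate positive functionals. Moreover, we have
\begin{equation}\label{cvol}
c(H^{d-1})=(H^d)^{(d-1)/d}.
\end{equation}
\end{thm}

\begin{proof}
Let $H$ be a polarization with $H^d=1$. We write it as a limit of nef divisors $N_j$, rescaled such that $N_j^d=1$. For nef $N$ with $N^d=1$, Theorem \ref{facts}(e) gives $N_j^{d-1}N\geq1$, and hence $H^{d-1}N\geq1$. On the other hand, $H^{d-1}N_j\to1$ by \ref{products}. So $c(H^{d-1})=1$, and $(N_j)$ is a minimizing sequence for $H^{d-1}$.

By homogeneity, \eqref{cvol} holds for every polarization $H$. Thus the functional $H^{d-1}$ is non-degenerate and determines $H^d$. It also determines $H/(H^d)^{1/d}$, which is the limit of its minimizing sequences. This proves injectivity. Surjectivity follows from Proposition \ref{cauchy}, after multiplying the limit by $c(\ell)^{1/(d-1)}$.

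The map is continuous by \eqref{lipschitz}. Conversely, suppose that $\ell_j=H_j^{d-1}$ converges to $\ell=H^{d-1}$. By Lemma \ref{coercive}, there are $\varepsilon_j\to0$ with $(1-\varepsilon_j)\ell\leq\ell_j\leq(1+\varepsilon_j)\ell$ on all nef divisors. Hence $c(\ell_j)\to c(\ell)$, and $H_j^d\to H^d$ by \eqref{cvol}. We choose nef divisors $N_j$ with
\[
N_j^d=1,\qquad\ell_j(N_j)\leq c(\ell_j)+1/j,\qquad\|N_j-H_j/(H_j^d)^{1/d}\|\leq1/j.
\]
They form a minimizing sequence for $\ell$, and so they converge to $H/(H^d)^{1/d}$. It follows that $H_j\to H$.
\end{proof}

Moriwaki's construction allows several different line bundles. If they are big, then a single polarization gives the same height.

\begin{cor}
Let $N_1,\dots,N_{d-1}$ be big and nef divisors. Then there is a unique polarization $H$ with $H^{d-1}=N_1\cdots N_{d-1}$.
\end{cor}

\begin{proof}
We have $N_i\succeq\varepsilon A$ for some $\varepsilon>0$. So $N_1\cdots N_{d-1}\geq\varepsilon^{d-1}A^{d-1}$ on nef divisors, and this functional is non-degenerate.
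\end{proof}

\subsection{Arbitrary product formulas}

In characteristic zero, the positive functional
\[
\deg_A(D)=A^{d-2}\cdot U\cdot D/\log2
\]
is the degree of $D$ on the generic fiber with respect to $A$. By definition, we have $h_A^{\mathrm{geom}}(x)=\deg_A(D_x)$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\ell$ be the functional of the $M$-field. By Proposition \ref{functional}, it is enough to prove the corresponding statements about functionals.

(i) The functional $\ell+A^{d-1}$ is non-degenerate because $A^{d-1}$ is. So Theorem \ref{minkowski} applies.

(ii) We have $\ell(U)=h(2)>0$. Let $N$ be nef with $N^d=1$. If $t>0$ satisfies $d\,t\,N^{d-1}U<1$, then $N-tU$ is big by Siu's inequality, and hence $\ell(N)\geq t\,\ell(U)$. We conclude that $N^{d-1}U>0$ and
\[
\ell(U)\leq d\,\ell(N)\,N^{d-1}U.
\]
Taking for $N$ a multiple of $A$, we see that $A^{d-1}U>0$. So the second inequality in Theorem \ref{facts}(e) gives $N^{d-1}U\leq C\deg_A(N)^{d-1}$, with $C$ independent of $N$. Therefore $\ell(N)\deg_A(N)^{d-1}$ has a positive lower bound. It follows that $\ell+\varepsilon\deg_A$ is non-degenerate, and Theorem \ref{minkowski} applies.

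(iii) For $d=2$, the functional of a nef class is additive in the class. For $\varepsilon>0$, let $H_\varepsilon$ be the polarization with functional $\ell+\varepsilon A$. If $\varepsilon'>\varepsilon$, then the polarizations $H_{\varepsilon'}$ and $H_\varepsilon+(\varepsilon'-\varepsilon)A$ have the same functional, and so they are equal. Hence $H=H_\varepsilon-\varepsilon A$ is independent of $\varepsilon$. It is the limit of the $H_\varepsilon$ for $\varepsilon\to0$. So it is nef, and its functional is $\ell$. If $H'$ is another such class, then $H'+A=H_1$, and thus $H'=H$.
\end{proof}

\section{Characterization of finitely generated fields}\label{sec3}

In this section, we prove Theorem \ref{thmC}. The link between its conditions is the number of elements of bounded height, which we estimate in the first subsection. The last subsection contains the example of Theorem \ref{thmD}.

\subsection{Counting elements of bounded height}

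In every $M$-field, we have
\begin{equation}\label{sum}
h(f-g)\leq h(f)+h(g)+h(2),
\end{equation}
because $|f-g|_v\leq\max(1,|2|_v)\max(|f|_v,|g|_v)$. The first lemma counts elements by their valuations, as in the theory of arithmetic Okounkov bodies \cite{YuV}.

\begin{lemma}\label{upper}
Let $K$ be an $M$-field which satisfies condition \textup{(i)} of Theorem \ref{thmC}. Then $\dim K\geq d$ and $\log n_K(T)=O(T^d)$ for $T\geq1$.
\end{lemma}

\begin{proof}
The value group of the prime field has rank at most one, and it is trivial in positive characteristic. Elements of $K$ whose values are linearly independent modulo this group are algebraically independent. This gives $\dim K\geq d$.

Let $q$ be the cardinality of the residue field. Suppose that $\nu$ takes at most $r$ values on the non-zero differences of a finite set $S\subset K$. We claim that $\#S\leq q^r$. If $\gamma$ is the smallest of these values, then the equivalence relation $\nu(f-g)>\gamma$ has at most $q$ classes in $S$. At most $r-1$ values occur within a class, and the claim follows by induction.

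If all elements of $S$ have height at most $T$, then $\|\nu(f-g)\|=O(T)$ for distinct $f,g\in S$, by \eqref{sum}. So we may take $r=O(T^d)$.
\end{proof}

\begin{lemma}\label{lower}
Let $K$ be an $M$-field and let $K'$ be a finitely generated subfield of dimension $e\geq1$, with functional $\ell$. For every big divisor $D\in\Div(K')$, we have
\[
\liminf_{T\to\infty}\frac{\log n_K(T)}{T^e}\geq\frac{\vol(D)}{e!\,\ell(D)^e},
\]
where the right-hand side is $\infty$ if $\ell(D)=0$.
\end{lemma}

\begin{proof}
For large $m$, we choose a non-zero $f_0\in\hat H^0(mD)$. By \ref{green}, every $f\in\hat H^0(mD)$ satisfies $\log|f|_v\leq m\,g_D(v)$ for all $v$. Hence $h(f/f_0)=h(f_0:f)\leq m\,\ell(D)$, and
\[
n_K(m\,\ell(D))\geq\#\hat H^0(mD).
\]
The claim follows, since $n_K$ is non-decreasing and the volume is a limit.
\end{proof}

The \emph{size} of a polynomial over $\ZZ$ is the maximum of its total degree and the logarithms of the absolute values of its coefficients. Over $\FF_p$, it is the total degree.

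\begin{lemma}\label{coefficients}
Let $K$ be finitely generated, and let $K_0$ and $A_0$ be as in Example \ref{toric}. For $f\in K$, the coefficients of the characteristic polynomial of $f$ over $K_0$ are quotients of polynomials of size $O(h_{A_0}(f)+1)$.
\end{lemma}

\begin{proof}
Let $n=[K:K_0]$ and let $L$ be a normal closure of $K/K_0$. The roots $f_1,\dots,f_n$ of the characteristic polynomial are images of $f$ under automorphisms of $L/K_0$. These automorphisms fix $A_0$. So the height of each $f_i$ with respect to $A_0$, computed on $L$, is $[L:K]\,h_{A_0}(f)$. If $b$ is an elementary symmetric function of the $f_i$, then
\[
D_{(1,f_1)}+\dots+D_{(1,f_n)}+nU-D_{(1,b)}
\]
is effective by \ref{green}. Intersecting with $A_0^{d-1}$, we get $h_{A_0}(b)=O(h_{A_0}(f)+1)$.

We may assume that $b\neq0$, and we write $b=P/Q$ in lowest terms. In characteristic $p$, the claim follows from Example \ref{toric}. In characteristic zero, let $w$ be the logarithmic Mahler measure of $P(2t_1,\dots,2t_{d-1})$. By \eqref{heightA}, we have $w\leq h_{A_0}(b)$. The Mahler measure of a polynomial is at least that of its homogeneous part of top degree, and so $w\geq\deg P\cdot\log2$. By Mahler's inequality, the coefficients of $P$ have absolute value at most $2^{(d-1)\deg P}e^w$. Hence $P$ has size $O(h_{A_0}(b))$, and the same holds for $Q$.
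\end{proof}

\subsection{The Artin--Whaples theorem}

\begin{proof}[Proof of Theorem \ref{thmC}]
Lemma \ref{upper} shows that (i) implies (ii).

Assume (ii), and let $\gamma<\infty$ be the lower limit. If $\dim K>d$, then $K$ has a finitely generated subfield of dimension $d+1$. Lemma \ref{lower} for this subfield contradicts $\gamma<\infty$. Hence $K$ is algebraic over a field $K_0$ of dimension $d$ as in Example \ref{toric}. Let $K'\subset K$ be any finite extension of $K_0$. We apply Lemma \ref{lower} to the divisor $A_0=D_a$ on $K'$. Using \eqref{volA}, we find
\[
[K':K_0]\log2\leq d!\,\gamma\,h(a)^d.
\]
The right-hand side does not depend on $K'$. Therefore $K$ is finite over $K_0$, and so it is finitely generated.

Let $\ell$ be the functional of $K$. Lemma \ref{lower} gives $d!\,\gamma\,\ell(N)^d\geq1$ for every nef divisor $N$ with $N^d=1$. So $\ell$ is non-degenerate. By Theorem \ref{minkowski}, or by Example \ref{dimone} if $d=1$, there is a unique pair $(c,H)$ with $H^d=1$ and $\ell=cH^{d-1}$. By Proposition \ref{functional}, the last equation is equivalent to $h=c\,h_H$. This proves (iii) and the uniqueness.

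Assume (iii). Lemma \ref{coercive} with $A=A_0$ gives $h_{A_0}=O(h)$; for $d=1$, this is obvious. We define a valuation $\nu_0$ of $K_0$ with values in the lexicographically ordered group $\ZZ^d$. In characteristic $p$, the value of a polynomial is its smallest exponent. In characteristic zero, we fix a prime $p$ and write a non-zero integral polynomial as $p^kP$ with $P\not\equiv0\pmod p$. Its value is $k$, followed by the smallest exponent of $P$ modulo $p$. In both cases, the value group is $\ZZ^d$ and the residue field is $\FF_p$. The value of a polynomial is bounded by a constant times its size.

Let $\nu$ be an extension of $\nu_0$ to $K$. Since $K/K_0$ is finite, the residue field of $\nu$ is finite and its value group is a lattice in $\QQ^d$. Let $f\in K^\times$ have characteristic polynomial $\sum b_iX^i$. Two non-zero terms of the equation $\sum b_if^i=0$ have the same value. Hence
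\[
\nu(f)=\frac{\nu_0(b_i)-\nu_0(b_j)}{j-i}
\]
for some $i<j$. By Lemma \ref{coefficients}, we get $\|\nu(f)\|=O(h(f)+1)$. This proves (i).

Finally, the order of growth of $\log n_K(T)$ follows from Lemmas \ref{upper} and \ref{lower}.
\end{proof}

\begin{rem}\label{classical}
Suppose that a point $v\in M$ has positive measure. Then $|\log|f|_v|=O(h(f))$ for $f\in K^\times$. If $v$ is non-trivial and discrete with finite residue field, then (i) holds with $d=1$. If $v$ is archimedean, we use it to embed $K$ into $\CC$. The elements of height at most $T$ lie in a disc of radius $e^{O(T)}$, and their mutual distances are at least $e^{-O(T)}$ by \eqref{sum}. So (ii) holds with $d=1$. In both cases, $K$ is a global field and $\ell$ is a multiple of the degree. This means that all places occur with their usual weights, up to a common factor. Thus we recover the theorem of \cite{AW}.
\end{rem}

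\begin{cor}
Let $K$ be an $M$-field which satisfies the conditions of Theorem \ref{thmC}, and let $K'$ be a subfield of dimension $e\geq2$. Then the restriction of $h$ to $K'$ is the height of a unique polarization of $K'$.
\end{cor}

\begin{proof}
We restrict the valuation $\nu$ from (i) to $K'$. As in the proof of Lemma \ref{upper}, the group $\nu(K'^\times)$ has rank at most $e$, and $\nu(K^\times)/\nu(K'^\times)$ has rank at most $d-e$. So $\nu(K'^\times)\cong\ZZ^e$, and $K'$ satisfies (i) with $e$ in place of $d$.
\end{proof}

\subsection{A product formula on $\QQ(t)$ without closed points}\label{exotic}

We start from the height in Example \ref{toric}. The idea is to replace the discrete valuation of each closed point by a small archimedean mass on a very small circle around that point. The circles influence each other, and we choose all radii at once by a fixed point argument.

\begin{art}\label{liouville}
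Let $\lambda_0$ be the uniform probability measure on the circle $|z|=2$. For non-zero $P\in\ZZ[t]$, we put $w(P)=\int\log|P|\,d\lambda_0$. By Jensen's formula, we have $w(P)\geq\deg P\cdot\log2$, and the sum of the absolute values of the coefficients of $P$ is at most $e^{2w(P)}$.

Let $P_1,P_2,\dots$ be the non-constant irreducible elements of $\ZZ[t]$ with positive leading coefficient. We choose a root $z_j$ of $P_j$. By the triangle inequality and Liouville's inequality, there are constants $C_j\geq1$ such that, for all non-zero $P\in\ZZ[t]$,
\begin{align}
\log|P(z)|&\leq C_jw(P)&&\text{if }|z-z_j|\leq1,\label{up}\\
\log|P(z_j)|&\geq-C_jw(P)&&\text{if }P(z_j)\neq0.\label{down}
\end{align}
For $0\leq r\leq1$, let $I_j(P,r)$ be the mean of $\log|P|$ on the circle $|z-z_j|=r$. If $P$ has leading coefficient $a$ and roots $\alpha$, then
\begin{equation}\label{jensen}
I_j(P,r)=\log|a|+\sum_\alpha\log\max(r,|\alpha-z_j|).
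\end{equation}
If $P(z_j)\neq0$, this function is continuous and non-decreasing on $[0,1]$, and \eqref{up} and \eqref{down} give
\begin{equation}\label{means}
|I_j(P,r)|\leq C_jw(P).
\end{equation}
We put $m_j=2^{-j-2}/C_j$ for $j\geq1$ and $m_0=1-\sum_{j\geq1}m_j$. Then $m_0\geq3/4$ and $\sum_{j\geq1}m_jC_j=1/4$.
\end{art}

\begin{proof}[Proof of Theorem \ref{thmD}]
For a point $r=(r_j)_{j\geq1}$ of the Hilbert cube $\prod_{j\geq1}[0,1]$, we put
\[
b_i(r)=m_0w(P_i)+\sum_{j\geq1,\,j\neq i}m_jI_j(P_i,r_j).
\]
We have $P_i(z_j)\neq0$ for $j\neq i$. By \eqref{means}, the series converges uniformly. So $b_i$ is continuous, and $b_i(r)\geq w(P_i)/2>0$. By \eqref{jensen}, the function $I_i(P_i,\cdot)$ is continuous and strictly increasing on $(0,1]$. It tends to $-\infty$ at $0$ and it is non-negative at $1$. Hence there is a unique $r_i'\in(0,1)$ with
\[
m_iI_i(P_i,r_i')=-b_i(r),
\]
and $r_i'$ depends continuously on $r$. By the Schauder--Tychonoff theorem, the map $r\mapsto r'$ has a fixed point $r$. All its coordinates are positive.

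Let $\lambda_j$ be the uniform probability measure on the circle $|z-z_j|=r_j$, and put $\mu=\sum_{j\geq0}m_j\lambda_j$. By \eqref{up}, the function $\log^+|P_i|$ is $\mu$-integrable. The fixed point equation then says that $\log|P_i|$ is integrable with integral zero. Every primitive polynomial is a product of polynomials $P_i$ up to sign. This proves the first claim.

The measure $\mu$ has no atoms. So almost every $z$ is transcendental and defines the absolute value $f\mapsto|f(z)|$ on $\QQ(t)$. We add the $p$-adic Gauss norms, each with measure one. The product formula holds for the $P_i$ and for the prime numbers, and hence for all of $\QQ(t)^\times$.

Let $P,Q$ be non-zero coprime elements of $\ZZ[t]$, and put $W=\max(w(P),w(Q))$. The Gauss norms do not contribute to $h(Q:P)$. For each $j$, one of the two polynomials does not vanish at $z_j$. So \eqref{means} gives
\[
h(P/Q)=\int_\CC\log\max(|P|,|Q|)\,d\mu\geq m_0W-\sum_{j\geq1}m_jC_jW\geq W/2.
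\]
If $h(P/Q)\leq T$, then $P$ and $Q$ have size $O(T)$ by \ref{liouville}. Hence $\log n_{\QQ(t)}(T)=O(T^2)$, which is condition (ii) of Theorem \ref{thmC}.
\end{proof}

\begin{rem}
The absence of closed points can be read off from the heights. For fixed $i$, consider the non-negative functions
\[
u_n(v)=\min\bigl(\log^+|1/P_i|_v,\ \log^+|1/(nP_i)|_v\bigr),\qquad n\geq1.
\]
They lie in the span of the functions $g_{D_x}$, and so their integrals are determined by $h$. In our example, $u_n$ vanishes at the Gauss norms, and its integral tends to zero by dominated convergence. At an absolute value which is trivial on $\QQ$, the function $u_n$ is independent of $n$. Hence no $M$-field structure with the same heights gives positive weight to the closed point $P_i=0$.

In the structure attached to a nef divisor on a model, or to a nef quasi-algebraic line bundle as in \cite{GH}, the weight of a closed point is its height. If $h(2)>0$, then the underlying divisor on $\PP^1_\QQ$ has positive degree, and these weights are unbounded. So the polarization in Theorem \ref{thmD} is of neither kind, and the completion $\NS(K)$ is needed in Theorems \ref{thmA} and \ref{thmC}.
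\end{rem}

\begin{thebibliography}{99}

\bibitem{AW}
E.~Artin and G.~Whaples.
Axiomatic characterization of fields by the product formula for valuations.
\emph{Bull. Amer. Math. Soc.}, 51:469--492, 1945.

\bibitem{BS}
F.~Balla\"y and M.~Sombra.
Approximation of adelic divisors and equidistribution of small points.
arXiv:2407.14978.

\bibitem{BDHS}
I.~Ben Yaacov, P.~Destic, E.~Hrushovski, and M.~Szachniewicz.
Globally valued fields: foundations.
arXiv:2409.04570.

\bibitem{BH}
I.~Ben Yaacov and E.~Hrushovski.
Globally valued function fields: existential closure.
arXiv:2212.07269.

\bibitem{BZ}
E.~Bombieri and U.~Zannier.
A note on heights in certain infinite extensions of $\QQ$.
\emph{Rend. Lincei Mat. Appl.}, 12:5--14, 2001.

\bibitem{BFJ}
S.~Boucksom, C.~Favre, and M.~Jonsson.
Differentiability of volumes of divisors and a problem of Teissier.
\emph{J. Algebraic Geom.}, 18:279--308, 2009.

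\bibitem{BPS}
J.I.~Burgos Gil, P.~Philippon, and M.~Sombra.
Arithmetic geometry of toric varieties. Metrics, measures and heights.
\emph{Ast\'erisque}, 360, 2014.

\bibitem{BPS3}
J.I.~Burgos Gil, P.~Philippon, and M.~Sombra.
Height of varieties over finitely generated fields.
\emph{Kyoto J. Math.}, 56:13--32, 2016.

\bibitem{Ch}
H.~Chen.
Arithmetic Fujita approximation.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 43:555--578, 2010.

\bibitem{CM}
H.~Chen and A.~Moriwaki.
\emph{Arakelov geometry over adelic curves}.
Lecture Notes in Mathematics 2258. Springer, 2020.

\bibitem{Cut}
S.D.~Cutkosky.
Teissier's problem on inequalities of nef divisors.
\emph{J. Algebra Appl.}, 14(9), 2015.

\bibitem{DF}
N.-B.~Dang and C.~Favre.
Intersection theory of nef b-divisor classes.
\emph{Compos. Math.}, 158:1563--1594, 2022.

\bibitem{FKL}
M.~Fulger, J.~Koll\'ar, and B.~Lehmann.
Volume and Hilbert function of $\RR$-divisors.
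\emph{Michigan Math. J.}, 65:371--387, 2016.

\bibitem{GuM}
W.~Gubler.
Heights of subvarieties over $M$-fields.
In \emph{Arithmetic geometry (Cortona, 1994)}, pages 190--227. Cambridge Univ. Press, 1997.

\bibitem{GuPisa}
W.~Gubler.
Local and canonical heights of subvarieties.
\emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 2:711--760, 2003.

\bibitem{GH}
W.~Gubler and J.~Hertel.
Local heights of toric varieties over non-archimedean fields.
\emph{Publ. Math. Besan\c{c}on}, 2017.

\bibitem{Ik}
H.~Ikoma.
On the concavity of the arithmetic volumes.
\emph{Int. Math. Res. Not.}, 2015. arXiv:1310.8424.

\bibitem{LX}
B.~Lehmann and J.~Xiao.
Positivity functions for curves on algebraic varieties.
\emph{Algebra Number Theory}, 13:1243--1279, 2019.

\bibitem{Mor}
A.~Moriwaki.
Arithmetic height functions over finitely generated fields.
\emph{Invent. Math.}, 140:101--142, 2000.

\bibitem{MorZ}
A.~Moriwaki.
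Zariski decompositions on arithmetic surfaces.
\emph{Publ. Res. Inst. Math. Sci.}, 48:799--898, 2012.

\bibitem{Sz}
M.~Szachniewicz.
Existential closedness of $\overline{\QQ}$ as a globally valued field via Arakelov geometry.
arXiv:2306.06275.

\bibitem{Yu}
X.~Yuan.
Big line bundles over arithmetic varieties.
\emph{Invent. Math.}, 173:603--649, 2008.

\bibitem{YuV}
X.~Yuan.
On volumes of arithmetic line bundles.
\emph{Compos. Math.}, 145:1447--1464, 2009.

\bibitem{YZ}
X.~Yuan and S.-W.~Zhang.
Adelic line bundles on quasi-projective varieties.
arXiv:2105.13587.

\bibitem{Zh}
S.-W.~Zhang.
Heights and energies of nef line bundles. I. Arithmetic measures and Monge--Amp\`ere equations.
arXiv:2612.39903.

\end{thebibliography}

\end{document}
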